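\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\tO}{\widetilde O}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title{Stochastic Conic Particle Descent for Mixed Packing and Covering:\\ Width-Independent Solvers in Time $\tO(N/\eps)$ and $\tO(N+(m+n)/\eps^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mixed packing and covering program asks for $x\ge0$ with $Px\le\one$ and $Cx\ge\one$, where the non-negative matrices $P$ and $C$ have $n$ columns and, in total, $m$ rows and $N$ non-zero entries. For pure packing or pure covering, relative accuracy $\eps$ can be reached in time $\tO(N/\eps)$, and also in time $\tO(N+(m+n)/\eps^2)$. Whether either bound holds for mixed programs has been an open problem. We show that both do, by adapting the stochastic exponential weights of the FastPart algorithm and their analysis against a shadow measure. We prove that: $\mathrm{(i)}$ a particle process with adaptive random clocks keeps its potential bounded in expectation, whatever the width of the program; $\mathrm{(ii)}$ this process solves mixed programs in time $\tO(N/\eps)$, where the best width-independent bound in terms of $N$ and $\eps$ was $\tO(N/\eps^2)$; $\mathrm{(iii)}$ a variant that also samples the constraints solves them in time $\tO(N+(m+n)/\eps^2)$, which answers a question of Koufogiannakis and Young.
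\end{abstract}

\section{Introduction}

\subsection{Linear programming with non-negative data}

Let $P$ and $C$ be non-negative matrices with $n$ columns. We consider the program
\begin{equation}\label{eq:M}\tag{$\mathcal M$}
\text{find } x\in\mathbb R_+^n\quad\text{such that}\quad Px\le\one\quad\text{and}\quad Cx\ge\one .
\end{equation}
The rows of $P$ are the \emph{packing} rows and those of $C$ the \emph{covering} rows. We write $A$ for the matrix obtained by stacking them, $m$ for its number of rows and $N$ for its number of non-zero entries. The input is the list of these entries. For $\eps\in(0,1]$, an \emph{$\eps$-solution} is a vector $x\ge0$ with $Px\le(1+\eps)\one$ and $Cx\ge\one$. We put $\cL=\log(2N/\eps)$, and $\tO$ hides powers of $\cL$.

A randomized algorithm \emph{solves} \eqref{eq:M} in a given time if it always stops within that time, returns either an $\eps$-solution or ``failure'', and fails with probability at most $1/2$ when \eqref{eq:M} is feasible. After $\lceil\log_2(1/\delta)\rceil$ independent failures one may thus declare the program infeasible, and a feasible program is so declared with probability at most $\delta$. Time is counted in real arithmetic, where $\exp$, $\log$ and a uniform random draw have unit cost.

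\paragraph{Normalization}
A variable that meets no packing row can be taken large enough to satisfy the covering rows it meets, and then removed together with them. A zero packing row can be removed, a zero covering row makes the program infeasible, and a program without covering rows is trivial. After rescaling the remaining variables, which takes linear time, the following holds.

\medskip\noindent
\textbf{Assumption $(\mathbf A_{\mathrm N})$.} \textit{There is a covering row, no row is zero, and $\max_iP_{ij}=1$ for every $j$.}

\medskip\noindent
In particular $m,n\le N$ and $N\ge2$. A candidate solution can be checked in time $O(N)$, and a run can be aborted when it exceeds its time budget. It is therefore enough to analyse feasible instances.

\medskip\noindent
\textbf{Assumption $(\mathbf A_{\mathrm F})$.} \textit{Program \eqref{eq:M} has a solution $x^\star$.}

\medskip\noindent
The two assumptions imply $x^\star_j\le1$ for every $j$.

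\subsection{Width-independent solvers}\label{s:earlier}

The cost of a generic first-order method on \eqref{eq:M} grows with the \emph{width}, that is, with the largest value of $(Ax)_i$ over the domain of the method \cite{PST}. Solvers that avoid this dependence go back to \cite{LN} for pure programs, in which $P$ or $C$ has a single row, and to \cite{Y01} for mixed ones.

Two running times stand out for pure programs. Koufogiannakis and Young \cite{KY} obtained $\tO(N+(m+n)/\eps^2)$ by building on the sampling scheme of Grigoriadis and Khachiyan \cite{GK}. Allen-Zhu and Orecchia \cite{AO} obtained $\tO(N/\eps)$ for packing by accelerated coordinate descent, and Wang, Rao and Mahoney \cite{WRM} extended this bound to covering.

For mixed programs, the best width-independent bounds known to us are $\tO(N/\eps^2)$, due to Young \cite{Y14} (see also \cite{Q}), and $\tO(N/\eps+m/\eps^2+n/\eps^3)$, due to Chekuri and Quanrud \cite{CQ}. Boob, Sawlani and Wang \cite{BSW} reach $\tO(Nw/\eps)$ through Sherman's area convexity \cite{S}, but their width $w$ can be as large as the number of non-zero entries in a row. The recent preprint \cite{DK} concerns the oracle complexity of packing and covering programs, whereas we count operations on explicit matrices.

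Two questions have thus remained open. Is there a width-independent $\tO(N/\eps)$ solver for \eqref{eq:M}? And, as asked in \cite{KY}, does the sampling technique of that paper extend to mixed programs?

We answer both positively. The starting point is the FastPart algorithm of De Castro, Gadat and Marteau \cite{FastPart}, a stochastic form of Chizat's conic particle descent \cite{C} for sparse optimization on measures. FastPart gives unnormalized weights to particles and multiplies them by the exponential of a cheap unbiased estimate of the gradient. Its analysis follows the entropy between these weights and a \emph{shadow} of the optimum. We use this scheme with the columns of $A$ as particles, whose positions do not move.

Section~\ref{s:algos} gives the two algorithms and Section~\ref{s:main} their guarantees. Section~\ref{s:rationale} explains the design and credits its ingredients. Applications are in Section~\ref{s:examples}, and proofs in Section~\ref{s:proofs} and Appendix~\ref{app}.

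\subsection{Two stochastic conic particle methods}\label{s:algos}

\subsubsection{Random clocks and extrapolation}

The first method accumulates a vector $X\in\mathbb R_+^n$ over a time interval $[0,1]$. The weight $\omega_j$ of particle $j$ is the speed at which $X_j$ grows. The parameters are
\begin{equation}\label{eq:param}
K=\Big\lceil\frac{8\log(52N)}{\eps}\Big\rceil,\qquad \theta=\frac1{nK},\qquad \ell=\log(2nK),\qquad B=8K\ell .
\end{equation}
Note that $K\ge37$. The seed $\theta\one$ will be added to the output, so we first delete the covering rows that it already satisfies. Every remaining row has $\sum_jA_{ij}\le nK$.

\paragraph{The potential}
Let $\sigma_i=1$ for a packing row and $\sigma_i=-1$ for a covering row. With $s=AX$, set
\begin{equation}\label{eq:J}
\rho_i=\frac{1+s_i}{1+t},\qquad J(t,X)=\sum_i\rho_i^{\sigma_iK},\qquad w_i=\frac{K\rho_i^{\sigma_iK}}{1+s_i}.
\end{equation}
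The gradient of $J$ and the \emph{activity} of column $j$ are
\[
J'_j=\frac{\partial J}{\partial X_j}=\sum_i\sigma_iA_{ij}w_i\qquad\text{and}\qquad a_j=\sum_iA_{ij}w_i\ge|J_j'| .
\]

\paragraph{Cached activities}
Keeping $a_j$ up to date would be too expensive. Each row stores instead a number $\hat w_i$, and each column stores $\hat a_j=\sum_iA_{ij}\hat w_i$. To \emph{refresh} row $i$ means to set $\hat w_i=2w_i$ and to correct the sums $\hat a_j$ accordingly.

\begin{algorithm}[ht]
\caption{Conic particle descent with random clocks}\label{alg:1}
Set $X_j=\omega_j=\theta$, the learning rate $\alpha_j=\ell$ and the age $b_j=0$ for all $j$. Refresh all rows. Then run the following process for $t\in[0,1]$.
\begin{enumerate}
\item \textbf{Drift.} Between events, $\dot X_j=\omega_j$ and $\dot b_j=\alpha_j\hat a_j$.
\item \textbf{Tick.} Column $j$ ticks at random with intensity
\begin{equation}\label{eq:rate}
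\lambda_j=8\Big(\alpha_j\hat a_j+\frac{K\omega_j}{X_j}\Big).
\end{equation}
At a tick, compute $J'_j$ and, using the values just before the tick, replace $(\omega_j,X_j)$ by
\begin{equation}\label{eq:tick}
\omega_j^+=\omega_j\,e^{-\alpha_jJ'_j/\lambda_j},\qquad X_j^+=X_j+\frac{\omega_j^+-\omega_j}{\lambda_j}.
\end{equation}
\item \textbf{Rebirth.} When $b_j$ reaches $B$, halve $\alpha_j$ and set $\omega_j=\theta$, $b_j=0$.
\item \textbf{Refresh.} Refresh row $i$ as soon as $\log(1+s_i)$ differs by at least $1/(4K)$ from its value at the previous refresh. Refresh all rows whenever $4Kt$ is an integer.
\end{enumerate}
Return $x=(X(1)+\theta\one)/(1-\eps/4)$.
\end{algorithm}

Since $w_i=K(1+s_i)^{\sigma_iK-1}(1+t)^{-\sigma_iK}$, the number $\log w_i$ stays within $\frac{K+1}{4K}+\frac14<\log2$ of its value at the last refresh. Hence
\begin{equation}\label{eq:cache}
a_j\le\hat a_j\le4a_j .
\end{equation}
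The process is simulated exactly, event by event; see Section~\ref{s:proof1}.

\subsubsection{Sampling the constraints}

A tick reads a whole column. The second method avoids this by drawing, at each iteration, one particle, two rows and a rounding threshold. Let $\eta=\eps/20$, $Q=(1-5\eta)P$, $\Lambda=\lceil C_0\cL\rceil$ and
\[
p=n(\Lambda+1),\qquad D=10\Lambda/\eta,\qquad M=\lceil150Dp/\eta\rceil .
\]
As $M=O(n\Lambda^2/\eps^2)$, we can fix the absolute constant $C_0$ so that
\begin{equation}\label{eq:Lambda}
e^\Lambda\ge20m^2(p+1)\qquad\text{and}\qquad2^\Lambda\ge M .
\end{equation}
Column $j$ owns $\Lambda+1$ particles $(j,g)$, one for each \emph{generation} $g=0,\dots,\Lambda$. Exactly one of them is \emph{active} at any time, and it determines the step $\delta_j=2^{-g-2}$. One further particle belongs to no column and is never active. For $a\ge0$ and $U\in(0,1)$, define the rounding
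\[
[a]_U=a\quad\text{if }a\ge\eta,\qquad\qquad[a]_U=\eta\,\one_{\{a\ge\eta U\}}\quad\text{if }a<\eta .
\]

\begin{algorithm}[ht]
\caption{Conic particle descent with sampled constraints}\label{alg:2}
Set $X=0$, all weights $\omega_\pi=1$ and all row counters $S_i=0$. Activate generation $0$. A covering row $k$ is \emph{live} while $S_k<\Lambda/\eta$. Repeat the following at most $M$ times.
\begin{enumerate}
\item Draw independently a particle $T$ with law proportional to $\omega$, a packing row $I$ with law proportional to $e^{S_i}$, a live covering row $I'$ with law proportional to $e^{-S_k}$, and $U$ uniform on $(0,1)$. Write $\hat q_{ij}=[\delta_jQ_{ij}]_U$ and $\hat c_{kj}=[\min(1,\delta_jC_{kj})]_U$.
\item If $T$ is the active particle of a column $j$, add $\delta_j$ to $X_j$, add $\hat q_{ij}$ to $S_i$ for every packing row $i$, and add $\hat c_{kj}$ to $S_k$ for every live covering row $k$.
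\item For every $j$, multiply the weight of the active particle by $(2-e^{\hat q_{Ij}})(2-e^{-\hat c_{I'j}})$. This particle is said to receive the \emph{packing charge} $\hat q_{Ij}$ and the \emph{covering charge} $\hat c_{I'j}$.
\item If an active particle $(j,g)$ with $g<\Lambda$ has total packing charge at least $D$, retire it and activate $(j,g+1)$. A retired particle keeps its weight.
\item Stop if some $\omega_\pi\ge e^{4\Lambda}$, or some packing row has $S_i\ge\Lambda/\eta$, or no covering row is live.
\end{enumerate}
Return $x=X/\min_k(CX)_k$, or ``failure'' if the denominator is zero.
\end{algorithm}

\subsection{Main results}\label{s:main}

\subsubsection{Boundedness of the potential and of the number of events}

In Algorithm~\ref{alg:1}, a tick and the refreshes it causes count as one event. Let $\tau_q$ be the minimum of $1$ and the time of the $q$-th event. The next two bounds are uniform in $q$ and do not involve the size of the entries of $A$.

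\begin{proposition}\label{prop:mass}
Assume $(\mathbf A_{\mathrm N})$ and $(\mathbf A_{\mathrm F})$. For every $q$ and every $t\in[0,1]$,
\[
\E\,J\big(t\wedge\tau_q,X(t\wedge\tau_q)\big)\le13N .
\]
\end{proposition}

\begin{proposition}\label{prop:count}
Assume $(\mathbf A_{\mathrm N})$ and $(\mathbf A_{\mathrm F})$. Up to time $\tau_q$ and in expectation, each column has $O(\cL)$ rebirths and $O(\cL^3/\eps)$ ticks, and each row has $O(\cL^2/\eps)$ refreshes. The implied constants are absolute.
\end{proposition}

\subsubsection{Acceleration without dependence on the width}

\begin{theorem}\label{thm:1}
Algorithm~\ref{alg:1}, run with a time budget and a final check, solves every program \eqref{eq:M} in time
\[
O\Big(\frac{N\cL^4}{\eps}\Big).
\]
\end{theorem}

Up to logarithms, this gains a factor $1/\eps$ over \cite{Y14}, removes the terms $m/\eps^2+n/\eps^3$ from \cite{CQ}, and removes the width from \cite{BSW}.

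\subsubsection{Separating the size of the input from the accuracy}

\begin{theorem}\label{thm:2}
Algorithm~\ref{alg:2}, run with a time budget and a final check, solves every program \eqref{eq:M} in time
\[
O\Big(N\cL^2+\frac{(m+n)\cL^3}{\eps^2}\Big).
\]
\end{theorem}

This is the better of the two bounds when $\eps\ge(m+n)/N$. For a dense square matrix it is nearly linear in the input for every $\eps\ge n^{-1/2}$.

\begin{remark}
Both algorithms are sequential and randomized, and neither outputs a certificate of infeasibility. We make no claim on parallel depth or on bit complexity, and we have not optimized the logarithmic factors.
\end{remark}

\section{Rationale of the algorithms}\label{s:rationale}

\subsection{An entropy identity}
Consider the flow $\dot X=\omega$, $\dot\omega_j=-\alpha_j\omega_jJ'_j$ with fixed learning rates, and the unnormalized entropy
\begin{equation}\label{eq:h}
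h(\omega,x)=x\log(x/\omega)-x+\omega\ge0,
\end{equation}
which is the one used in \cite{FastPart,C}. Differentiation gives
\[
\frac{\mathrm d}{\mathrm dt}\Big(J+\sum_j\frac{h(\omega_j,x_j^\star)}{\alpha_j}\Big)=\partial_tJ+\sum_jx^\star_jJ'_j .
\]
The right-hand side is the rate at which $J$ would change if $X$ moved with velocity $x^\star$, and it is at most $O(m)$. The task is to keep this property while visiting each column only $\tO(1/\eps)$ times.

\subsection{Unbiased ticks and extrapolation}
The sum of $J'_j/\lambda_j$ over the ticks of $j$ is an unbiased estimate of $\int J'_j\,\mathrm dt$, whatever the intensity. As in \cite{FastPart}, using it in the exponential update leaves a positive second-order term. The jump of $X_j$ in \eqref{eq:tick} reverses the sign of that term. This jump is the extrapolation step of accelerated and primal--dual coordinate methods \cite{FR,CERS,AO}. Poisson clocks were used for acceleration in \cite{Even}. Sidford and Tian \cite{ST} sample coordinates according to their current local curvature for $\ell_\infty$ regression, and lazily refreshed sums appear in \cite{Y14}.

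\subsection{Rebirth}
The obstacle specific to mixed programs is cancellation: the activity $a_j$ can be large while $J'_j$ is small. A large curvature then brings no large decrease of $J$, and the gradient truncation of \cite{AO} does not apply. Choosing $\alpha_j$ according to the largest value that $a_j$ ever takes could make the entropy term too large.

Instead, the clock speeds up during a burst of activity, and $\alpha_j$ responds only to the \emph{accumulated} activity, in the spirit of \cite{DHS}. A rebirth raises the entropy by at most $x^\star_j\,O(\ell/\alpha_j)$, up to the seed. This is a fraction $O(1/K)$ of $x_j^\star\int a_j\,\mathrm dt$ over the life that has just ended. Summed over $j$, it has the same effect as perturbing each constraint by a factor $1\pm O(1/K)$, which is harmless. The second term of \eqref{eq:rate} keeps the relative jumps of $X_j$ below $1/K$. This preserves positivity and removes the need for a bound on the width. These two devices are, to our knowledge, the new ingredients.

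Algorithm~\ref{alg:2} adds rebirth to the coupled sampling of \cite{GK,KY}. Its product potential and its common rounding threshold are adapted from \cite{KY}.

\section{Some examples from inverse problems and scheduling}\label{s:examples}

\subsection{Non-negative linear systems}
Let $G$ be a non-negative matrix, such as a tomography operator or a convolution kernel on a grid, and let $y$ have positive entries. Suppose that $Gx=y$ has a solution $x\ge0$. Taking $P=C=\mathrm{diag}(y)^{-1}G$, both theorems give $x\ge0$ with $y\le Gx\le(1+\eps)y$. A budget on $\|x\|_1$ or upper bounds on the variables can be imposed, up to the factor $1+\eps$, by adding packing rows.

\subsection{Minimizing the largest load}
\begin{corollary}
Assume $(\mathbf A_{\mathrm N})$ and let $\mu^\star=\min\{\mu:\ Px\le\mu\one,\ Cx\ge\one,\ x\ge0\}$. With probability at least $1/2$, a solution of value at most $(1+\eps)^2\mu^\star$ can be found in time $\tO(\min\{N/\eps,\,N+(m+n)/\eps^2\})$.
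\end{corollary}
\begin{proof}
Let $\mu_0=\max_k1/\max_jC_{kj}$. An optimal $x$ has $x_j\le\mu^\star$, so $\mu^\star\ge\mu_0/n$. Covering each row by its best column gives $\mu^\star\le m\mu_0$. Run a binary search on a geometric grid of ratio $1+\eps$ spanning this interval. It makes $O(\cL)$ calls. Repeat each of them $O(\cL)$ times, so that with probability at least $1/2$ every call with $\mu\ge\mu^\star$ succeeds. The search then ends with a success at some $\mu\le(1+\eps)\mu^\star$.
\end{proof}
An example is the fractional makespan on unrelated machines, with one packing row per machine and one covering row per job.

\section{Proof of the main results}\label{s:proofs}

Assumptions $(\mathbf A_{\mathrm N})$ and $(\mathbf A_{\mathrm F})$ hold throughout this section. We start with the size of a tick of column $j$ in Algorithm~\ref{alg:1}. Put
\[
u=\frac{\alpha_jJ_j'}{\lambda_j},\qquad\Delta=\omega_j(e^{-u}-1),\qquad d=\frac{\Delta}{\lambda_j},
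\]
so that $\omega_j^+=\omega_j+\Delta$ and $X_j^+=X_j+d$. By \eqref{eq:rate} and \eqref{eq:cache} we have $|u|\le1/8$. Since $e^{1/8}-1\le1/7$,
\begin{equation}\label{eq:size}
|\Delta|\le\frac87\,\omega_j|u|\qquad\text{and}\qquad|d|\le\frac{\omega_j}{7\lambda_j}\le\frac{X_j}{56K}.
\end{equation}
Consequently, up to time $\tau_q$, the variables $X_j,\omega_j,\alpha_j$ stay in a deterministic compact subset of $(0,\infty)$, and the intensities are bounded. We may thus use the compensation formula for point processes \cite{Bremaud}: for a bounded predictable process $\varphi$ and a stopping time $\tau\le\tau_q$,
\begin{equation}\label{eq:comp}
\E\sum_{\text{ticks $t\le\tau$ of }j}\varphi(t)=\E\int_0^\tau\lambda_j(t)\varphi(t)\,\mathrm dt .
\end{equation}

\subsection{Proof of Proposition \ref{prop:mass}}

\step{Step 1: The shadow and the Lyapunov function.}
The shadow is $\bar x=x^\star+\theta\one$. It satisfies
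\[
\theta\le\bar x_j\le2,\qquad P\bar x\le(1+1/K)\one,\qquad C\bar x\ge\one,\qquad h(\theta,\bar x_j)\le\bar x_j\log(2/\theta)=\ell\bar x_j .
\]
Define
\[
V=J(t,X)+\sum_j\frac1{\alpha_j}\Big(h(\omega_j,\bar x_j)+\frac{\bar x_jb_j}{4K}\Big)\ \ge\ J(t,X).
\]
At time $0$ a packing row has $s_i\le1/K$ and contributes at most $e$ to $J$, and a covering row contributes at most $1$. As $\alpha_j=\ell$, we get $V(0)\le3m+2n$.

A refresh does not change $V$. Just before a rebirth of $j$, the $j$-th term of the sum is at least $\bar x_jB/(4K\alpha_j)=2\ell\bar x_j/\alpha_j$. Just after, it equals $2h(\theta,\bar x_j)/\alpha_j\le2\ell\bar x_j/\alpha_j$, where $\alpha_j$ still denotes the old rate. So a rebirth does not increase $V$. Between events, \eqref{eq:cache} gives
\begin{equation}\label{eq:drift}
\dot V\le\partial_tJ+\sum_j\omega_jJ'_j+\frac1K\sum_j\bar x_ja_j .
\end{equation}

\step{Step 2: Effect of a tick.}
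Since $A_{ij}X_j\le s_i$,
\[
\frac{\partial^2J}{\partial X_j^2}=\sum_i(K-\sigma_i)\frac{A_{ij}^2w_i}{1+s_i}\le\frac{(K+1)a_j}{X_j}.
\]
At fixed $t$, the $i$-th term is proportional to $(1+s_i)^{\sigma_iK-2}$. When $X_j$ moves to $X_j+d$, the relative change of each $1+s_i$ is at most $1/(56K)$, by \eqref{eq:size}. Each term is therefore multiplied by at most $(1-\frac1{56K})^{-(K+2)}\le3/2$. The second derivative is thus at most $2Ka_j/X_j$ on the whole segment, and the jump of $J$ is at most $J'_jd+Ka_jd^2/X_j$.

By \eqref{eq:h}, the jump of $h(\omega_j,\bar x_j)$ is $\bar x_ju+\Delta$. Let $\mathsf D_jV$ denote the jump of $V$. Using $J'_j=\lambda_ju/\alpha_j$, we find
\begin{align*}
\omega_jJ'_j+\lambda_j\mathsf D_jV
&\le\omega_jJ'_j+J'_j\Delta+\frac{Ka_j\Delta^2}{\lambda_jX_j}+\frac{\lambda_j}{\alpha_j}(\bar x_ju+\Delta)\\
&=\bar x_jJ'_j+\frac{\lambda_j\omega_j}{\alpha_j}\big((1+u)e^{-u}-1\big)+\frac{Ka_j\Delta^2}{\lambda_jX_j}.
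\end{align*}
For $|u|\le1/8$ we have $(1+u)e^{-u}-1=-\int_0^ure^{-r}\,\mathrm dr\le-u^2/3$. Moreover \eqref{eq:rate} gives $a_j\le\lambda_j/(8\alpha_j)$ and $K/X_j\le\lambda_j/(8\omega_j)$. With \eqref{eq:size}, this yields
\[
\frac{Ka_j\Delta^2}{\lambda_jX_j}\le\frac{\lambda_j\Delta^2}{64\,\alpha_j\omega_j}\le\frac{\lambda_j\omega_j}{\alpha_j}\,\frac{u^2}{49}.
\]
The negative term dominates, so that
\begin{equation}\label{eq:key}
\omega_jJ'_j+\lambda_j\mathsf D_jV\le\bar x_jJ'_j .
\end{equation}

\step{Step 3: Summation over the rows.}
From \eqref{eq:J} we have $\partial_tJ=-\sum_i\sigma_iw_i\rho_i$. Combining \eqref{eq:drift} and \eqref{eq:key},
\[
\dot V+\sum_j\lambda_j\mathsf D_jV\le\sum_i\sigma_iw_i\Big(\big(1+\tfrac{\sigma_i}K\big)(A\bar x)_i-\rho_i\Big)\le\sum_i\sigma_iw_i(\kappa_i-\rho_i),
\]
where $\kappa_i=(1+1/K)^2$ for a packing row and $\kappa_i=1-1/K$ for a covering row. The function $\phi_i(\rho)=\rho^{\sigma_iK}$ is convex and positive on $(0,\infty)$, and $\sigma_iw_i=\phi_i'(\rho_i)/(1+t)$. Hence
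\[
\sigma_iw_i(\kappa_i-\rho_i)\le\frac{\phi_i(\kappa_i)-\phi_i(\rho_i)}{1+t}\le\phi_i(\kappa_i)\le\max(e^2,4)\le8 .
\]

\step{Step 4: Conclusion.}
By \eqref{eq:comp} and the previous steps, $\E V(t\wedge\tau_q)\le V(0)+8m\le11m+2n\le13N$. \qed

\subsection{Proof of Proposition \ref{prop:count}}

\step{Step 1: Final values.}
Each column has a packing entry equal to $1$, and for that row $X_j\le s_i\le2\rho_i\le2J^{1/K}$. Proposition~\ref{prop:mass} and Jensen's inequality give $\E\max_jX_j(\tau_q)\le2(13N)^{1/K}\le3$. Let $Y$ be one of the processes $X_j$ or $1+s_i$. Recall that $X_j(0)=1/(nK)$ and that row sums are at most $nK$. By Jensen's inequality again,
\begin{equation}\label{eq:range}
\E\log\frac{Y(\tau_q)}{Y(0)}\le\log(1+3nK)\le2\ell .
\end{equation}

\step{Step 2: The drift dominates the jumps.}
Write $Y=\gamma_0+\sum_j\gamma_jX_j$ with non-negative coefficients. The total drift of $\log Y$ is
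\[
I_Y=\int_0^{\tau_q}\frac{\sum_j\gamma_j\omega_j}{Y}\,\mathrm dt\ge0 .
\]
At a tick of $j$ we have $\gamma_j|d|/Y\le1/56$ by \eqref{eq:size}. So $\log Y$ jumps, in absolute value, by at most
\[
\frac{56}{55}\,\frac{\gamma_j|d|}Y\le\frac{\gamma_j\omega_j}{6\lambda_jY}.
\]
By \eqref{eq:comp}, the absolute values of all the jumps have an expected sum of at most $\E I_Y/6$. Then \eqref{eq:range} gives $\frac56\E I_Y\le2\ell$. Denoting by $\mathrm{TV}$ the total variation of a path on $[0,\tau_q]$, we obtain
\begin{equation}\label{eq:TV}
\E I_Y\le3\ell\qquad\text{and}\qquad\E\,\mathrm{TV}(\log Y)\le\tfrac76\,\E I_Y\le3\ell .
\end{equation}

\step{Step 3: Refreshes.}
Row $i$ is refreshed at most $4K+1+4K\,\mathrm{TV}(\log(1+s_i))$ times. By \eqref{eq:TV}, the expectation of this number is $O(K\ell)=O(\cL^2/\eps)$.

\step{Step 4: Rebirths.}
During the $r$-th life of column $j$ we have $\alpha_j=2^{1-r}\ell$. If this life is completed, the integral of $\hat a_j$ over it is $B/\alpha_j=2^{r-1}\cdot8K$. On the other hand $\hat a_j\le4a_j\le4nK^2J$, because $A_{ij}\le nK$ and $\sum_iw_i\le KJ$. The number $R_j$ of rebirths therefore satisfies
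\[
8K(2^{R_j}-1)\le4nK^2\int_0^{\tau_q}J\,\mathrm dt .
\]
The last integral has expectation at most $13N$ by Proposition~\ref{prop:mass}. Hence $\E2^{R_j}\le1+7nKN$, and $\E R_j=O(\cL)$ by Jensen's inequality.

\step{Step 5: Ticks.}
The integral of $\alpha_j\hat a_j$ over one life is at most $B$. By \eqref{eq:rate}, \eqref{eq:comp} and \eqref{eq:TV}, the expected number of ticks of $j$ is at most
\[
8B(\E R_j+1)+8K\,\E I_{X_j}=O(K\ell\cL)=O(\cL^3/\eps).
\]
This proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:1}}\label{s:proof1}

\step{Step 1: Accuracy.}
By Proposition~\ref{prop:count} and Markov's inequality, $\mathbb P(\tau_q<1)\to0$ as $q\to\infty$. So the process almost surely reaches time $1$ after finitely many events. By Fatou's lemma and monotone convergence, both propositions remain true with $1$ in place of $\tau_q$.

In particular $J(1,X(1))\le52N$ with probability at least $3/4$. On this event, \eqref{eq:param} gives $\rho_i^{\sigma_i}\le e^{\eps/8}$ for every row, and $s_i=2\rho_i-1$. For a packing row,
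\[
\big(P(X(1)+\theta\one)\big)_i\le2e^{\eps/8}-1+\frac1K\le1+0.3\,\eps\le(1+\eps)(1-\eps/4).
\]
For a covering row that was kept, $(CX(1))_i\ge2e^{-\eps/8}-1\ge1-\eps/4$. The deleted rows are satisfied by $\theta\one$, and $X(1)\ge0$. The returned vector is therefore an $\eps$-solution.

\step{Step 2: Exact simulation.}
Between the events that concern them, $X_j$, $b_j$ and $s_i$ are affine functions of $t$. We store their two coefficients, so that any of them, and hence any $w_i$, can be evaluated in constant time. A priority queue holds the next multiple of $1/(4K)$ and the following times.
\begin{itemize}
\item For each row, the time at which its current drift would trigger a refresh.
\item For each column, the time at which its current drift would trigger a rebirth.
\item For each column, two candidate tick times, one for each term of \eqref{eq:rate}. When drawn at time $t_0$, they solve $8\alpha_j\hat a_j(t-t_0)=E_1$ and $8K\log(X_j(t)/X_j(t_0))=E_2$, where $E_1,E_2$ are fresh standard exponential variables.
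\end{itemize}
All these times have closed forms. We recompute those of a row or column whenever its data change. Since the exponential law has no memory, the ticks have intensity \eqref{eq:rate}.

Let $N_j$ and $N^i$ be the numbers of non-zero entries in column $j$ and row $i$. A tick or a rebirth of $j$ reads and updates only that column and the rows it meets. It costs $O(N_j\log N)$, apart from the refreshes it causes. A refresh of row $i$ updates only that row and the columns it meets, and costs $O(N^i\log N)$.

\step{Step 3: Running time.}
We have $\sum_jN_j=\sum_iN^i\le N$. By Proposition~\ref{prop:count}, the expected time is at most $\mathfrak CN\cL^4/\eps$ for an absolute constant $\mathfrak C$. We abort at four times this value, which happens with probability at most $1/4$. The run succeeds with probability at least $1/2$. \qed

\subsection{Proof of Theorem \ref{thm:2}}

Let $\tau\le M$ be the number of iterations performed by Algorithm~\ref{alg:2}. Note that $\hat q_{ij}\le1/4$ and $\hat c_{kj}\le1$. One iteration at most doubles a weight, so $\log\omega_\pi\le5\Lambda$ at all times.

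\step{Step 1: A supermartingale.}
Let
\[
\Psi=\Big(\sum_{i\text{ packing}}e^{S_i}\Big)\Big(\sum_{k\text{ live}}e^{-S_k}\Big)\Big(\sum_\pi\omega_\pi\Big).
\]
Condition on the past and on $U$. If $\pi$ is the active particle of column $j$, put $F(i,k,\pi)=(e^{\hat q_{ij}}-1)-(1-e^{-\hat c_{kj}})$. If $\pi$ is inactive, put $F(i,k,\pi)=0$. Then $|F|<1$.

We use $(1+a)(1-b)\le1+a-b$ for $a,b\ge0$, and the fact that removing a live row only decreases $\Psi$. The product of the first two factors of $\Psi$ is multiplied by at most $1+\E[F(I,I',T)\mid T]$. The third factor is multiplied by at most $1-\E[F(I,I',T)\mid I,I']$. These two bounds are positive and independent, with means $1+\E F$ and $1-\E F$, whose product is at most $1$. Hence $\Psi$ is a supermartingale. It starts below $m^2(p+1)$, so \eqref{eq:Lambda} and Markov's inequality give
\begin{equation}\label{eq:Psi}
\Psi\le e^\Lambda\quad\text{at time }\tau,
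\end{equation}
with probability at least $19/20$.

\step{Step 2: Accuracy at a stop.}
By Lemma~\ref{lem:tech}$(ii)$, the processes $\exp((1-\eta)(QX)_i-S_i)$ and $\exp(S_k-(1+\eta)(CX)_k)$ are supermartingales starting at $1$. Let $S^+$ be the largest packing counter and $S^-$ the smallest covering counter at time $\tau$. With probability at least $1-me^{-\Lambda}\ge19/20$,
\begin{equation}\label{eq:conc}
(1-\eta)\max_i(QX)_i\le S^++\Lambda\qquad\text{and}\qquad(1+\eta)\min_k(CX)_k\ge S^--\Lambda .
\end{equation}
Suppose that \eqref{eq:Psi} and \eqref{eq:conc} hold and that a stopping rule was met. We always have $S^+\le\Lambda/\eta+1$. If no row is live, then $S^-\ge\Lambda/\eta$. Otherwise $S^-$ is attained at a live row, and \eqref{eq:Psi} gives
\[
S^-\ge S^++\log\sum_\pi\omega_\pi-\Lambda .
\]
Here $\sum_\pi\omega_\pi\ge1$, because one particle is never active. Depending on the rule that was met, we get $S^-\ge S^++3\Lambda$ or $S^-\ge\Lambda/\eta-\Lambda$. In every case $S^->\Lambda$ and $(S^++\Lambda)/(S^--\Lambda)\le(1+2\eta)/(1-2\eta)$. Therefore
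\[
\frac{\max_i(PX)_i}{\min_k(CX)_k}\le\frac{(1+\eta)(1+2\eta)}{(1-\eta)(1-2\eta)(1-5\eta)}\le1+20\eta=1+\eps .
\]
The last inequality holds because the middle expression is convex in $\eta$, equals $1$ at $0$, and is less than $2$ at $1/20$. The output is then an $\eps$-solution.

\step{Step 3: Total charge.}
Let $q(\pi)$ and $c(\pi)$ be the total packing and covering charges of a particle $\pi$ at time $\tau$. In generations $g<\Lambda$ we have $q(\pi)\le D+1$. In the last generation, $\E q(\pi)\le M2^{-\Lambda-2}\le1$ by \eqref{eq:Lambda}. Lemma~\ref{lem:tech}$(iii)$ gives
\[
\tfrac13c(\pi)-\tfrac32q(\pi)\le\log\omega_\pi\le5\Lambda .
\]
Since $D\ge200\Lambda$, the total charge $Z=\sum_\pi(q(\pi)+c(\pi))$ satisfies
\begin{equation}\label{eq:Z}
\E Z\le p\big(15\Lambda+\tfrac{11}2(D+1)\big)\le7Dp .
\end{equation}

\step{Step 4: Growth along the shadow.}
Give the particle $\pi=(j,g)$ the shadow weight $r_\pi=2^{g+2}x_j^\star$, and let $\Gamma=\sum_\pi r_\pi\log\omega_\pi$. Fix an iteration and condition on the past, on $I$ and on $I'$. Write $r_j=x^\star_j/\delta_j$ for the shadow weight of the active particle, and put $q_j=\delta_jQ_{Ij}$ and $c_j=\min(1,\delta_jC_{I'j})$.

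We have $\sum_jr_jq_j=(Qx^\star)_I\le1-5\eta$, and in particular $r_jq_j\le1$. By Lemma~\ref{lem:tech}$(i)$ and $(iii)$,
\[
\sum_jr_j\E\log(2-e^{\hat q_{Ij}})\ge-\sum_jr_j\big((1+2\eta)q_j+2q_j^2\big)\ge-(1-3\eta)-2\sum_jq_j .
\]
The terms $\log(2-e^{-\hat c_{I'j}})$ are non-negative, so in a lower bound we may replace $r_j$ by $\min(r_j,1/c_j)$. This gives
\[
\sum_jr_j\E\log(2-e^{-\hat c_{I'j}})\ge(1-\eta)\sum_j\min(r_jc_j,1)-\sum_jc_j\ge1-\eta-2\sum_jc_j .
\]
The last step uses $\sum_j\min(r_jc_j,1)\ge1-\sum_jc_j$. This is clear if some $c_j=1$, and otherwise it follows from $\sum_jr_jc_j=(Cx^\star)_{I'}\ge1$. Adding the two bounds and summing over the iterations, we get at time $\tau$
\begin{equation}\label{eq:lowG}
\E\Gamma\ge2\eta\,\E\tau-2\,\E Z .
\end{equation}

\step{Step 5: Number of iterations.}
Only particles that have been active contribute to $\Gamma$. Those of generation $0$ have total shadow weight at most $4n$. Each of the others has twice the shadow weight of its predecessor, which retired with packing charge at least $D$. Thus
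\[
\Gamma\le5\Lambda\Big(4n+\frac2D\sum_\pi r_\pi q(\pi)\Big).
\]
At each iteration, $\sum_\pi r_\pi q(\pi)$ grows in conditional expectation by $(Qx^\star)_I\le1$. Hence $\E\Gamma\le20\Lambda n+\eta\,\E\tau$. Together with \eqref{eq:Z} and \eqref{eq:lowG}, this yields
\[
\eta\,\E\tau\le20\Lambda n+14Dp\le15Dp .
\]
So $\mathbb P(\tau=M)\le1/10$, and a stopping rule is met with probability at least $9/10$.

\step{Step 6: Running time.}
A rounded entry is non-zero exactly when the unrounded one is at least $\eta U$. For each column we keep its entries in $Q$ and in the live rows of $C$ in a sorted linked list. For each row we keep a binary heap with keys $\delta_jQ_{ij}$ or $\delta_jC_{kj}$. The non-zero rounded entries of a row or column can then be listed in time proportional to one plus their number. Each key changes at most $\Lambda$ times, so building and maintaining these structures costs $O(N\cL^2)$. The three sampling laws are kept in binary trees of partial sums, at cost $O(\cL)$ per draw or update.

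Every non-zero rounded entry is at least $\eta$. There are therefore at most $m(\Lambda/\eta+1)/\eta$ updates of counters and at most $Z/\eta$ updates of weights. There are at most $M=O(n\cL^2/\eps^2)$ iterations. By \eqref{eq:Z}, the expected time is $O(N\cL^2+(m+n)\cL^3/\eps^2)$. We abort at ten times this bound. The failure probability is at most $\frac1{20}+\frac1{20}+\frac1{10}+\frac1{10}<\frac12$. \qed

\appendix
\section{Technical results for Theorem \ref{thm:2}}\label{app}

\begin{lemma}\label{lem:tech}
Let $0<\eta\le1/20$, $a\ge0$ and $\hat a=[a]_U$, with $U$ uniform on $(0,1)$.
\begin{itemize}
\item[$(i)$] $\E\hat a=a$ and $\E\hat a^2\le a^2+\eta a$.
\item[$(ii)$] $\E e^{-\hat a}\le e^{-(1-\eta)a}$ and $\E e^{\hat a}\le e^{(1+\eta)a}$.
\item[$(iii)$] For $q\in[0,1/4]$ and $c\in[0,1]$,
\[
\log(2-e^q)\ge-q-2q^2\ge-\tfrac32q\qquad\text{and}\qquad\log(2-e^{-c})\ge\max\big(c-c^2,\tfrac13c\big).
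\]
\end{itemize}
\end{lemma}
\begin{proof}
If $a\ge\eta$ then $\hat a=a$, and $(i)$ and $(ii)$ are clear. Otherwise $\hat a$ equals $\eta$ with probability $a/\eta$ and $0$ with the remaining probability. This gives $(i)$, and also $\E e^{\pm\hat a}=1+a(e^{\pm\eta}-1)/\eta$. Claim $(ii)$ then follows from $e^{\pm\eta}-1\le\pm\eta+\eta^2$ and $1+z\le e^z$.

For $(iii)$, the function $-\log(1-(e^q-1))$ has non-negative Taylor coefficients. So $(-\log(2-e^q)-q)/q^2$ increases on $(0,1/4]$, and its value at $1/4$ is less than $1.4$. Next, $f(c)=\log(2-e^{-c})$ has $f(0)=0$, $f'(0)=1$ and $f''(c)=-2e^c/(2e^c-1)^2\in[-2,0]$. Taylor's formula gives $f(c)\ge c-c^2$, and concavity gives $f(c)\ge cf(1)\ge c/3$.
\end{proof}

\end{document}
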